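\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\ee}{\mathfrak e}
\newcommand{\PP}{\mathcal P}
\newcommand{\ok}{\overline k}
\newcommand{\uk}{\underline k}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Harmonic mean curvature flow]{Harmonic mean curvature flow\\ of star-shaped hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the harmonic mean curvature flow contracts every closed, strictly star-shaped $C^{1,1}$ hypersurface in $\R^{n+1}$, $n\ge2$, to a round point. No sign condition is imposed on the curvature. The weak solution is unique, is of class $C^{1,1}$ for positive times, and becomes smooth and strictly convex before it disappears. In $\R^3$ its lifespan is the least area needed to enclose the initial surface, divided by $4\pi$. We also construct smooth, star-shaped, mean convex surfaces for which the classical flow breaks down long before this time. These results settle the star-shaped problem left open by Daskalopoulos and Sesum.
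\end{abstract}

\maketitle

\section{Introduction}

This paper concerns closed hypersurfaces $\Sigma_t=\partial\Omega_t$ in $\R^{n+1}$, $n\geq2$, which move by the \emph{harmonic mean curvature flow}
\begin{equation}\tag{HMCF}
\frac{\partial X}{\partial t}=-F\,\nu,\qquad
F=\frac{\sigma_n}{\sigma_{n-1}}=\Big(\frac1{\lambda_1}+\dots+\frac1{\lambda_n}\Big)^{-1}.
\end{equation}
Here $\Omega_t$ is compact, $\nu$ is the outer unit normal, $\lambda_1\le\dots\le\lambda_n$ are the eigenvalues of the shape operator $A$, and $\sigma_k$ is their $k$-th elementary symmetric function. The equation is weakly parabolic on the G\aa rding cone $\Gamma$, the component of $\{\sigma_{n-1}>0\}$ containing the positive definite matrices. For surfaces, $F=K/H$ and $\Gamma=\{H>0\}$.

Andrews \cite{A} proved that smooth, strictly convex hypersurfaces shrink to round points under the HMCF. Weakly convex data were studied by Dieter \cite{Di} and by Caputo and Daskalopoulos \cite{CD}. The latter found that flat sides persist, with boundaries moving by curve shortening; see also \cite{CDS,AMZ}. Much less is known without convexity. The speed then changes sign, and the equation is degenerate where $\sigma_n=0$ and singular where $\sigma_{n-1}=0$. Surfaces of revolution with $K<0$ were treated by Daskalopoulos and Hamilton \cite{DH}.

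Under the HMCF cylinders are stationary and negatively curved necks open up. One may therefore hope for a version of Grayson's theorem \cite{G}, which neck pinches rule out for the mean curvature flow. Daskalopoulos and Sesum \cite{DS} took up this problem for star-shaped surfaces in $\R^3$ with $H>0$. They proved short time existence. For the regularized speed $K/H+\ep H$ they showed that either $H\to0$ somewhere or the surface shrinks to a point. Their convergence result for the HMCF is conditional on the first alternative not occurring, which they verified for surfaces of revolution. It remained open whether $H$ can reach zero, and what becomes of the surface if it does.

We will answer both questions. The mean curvature can reach zero. Nevertheless the flow always continues, in a unique way, to a round point. The latter holds in every dimension and with no assumption on the sign of any curvature.

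To state this, we extend $F$ to all symmetric matrices by
\begin{equation}\label{F}
F(A)=\inf\{\tr(MAM):\ M=M^T,\ \tr M=1\}\in[-\infty,\infty).
\end{equation}
This agrees with $\sigma_n/\sigma_{n-1}$ on $\Gamma$ (Lemma \ref{alg}). Throughout, $v$ denotes inward normal velocity. Weak solutions are defined by comparison with smooth barriers, much as in \cite{CDS,AMZ} for convex bodies.

\begin{defn}
A smooth family of compact domains $D_t$, $a\le t\le b$, is an \emph{inner barrier} if $v>F(A)$ on $\partial D_t$. It is an \emph{outer barrier} if $A\in\Gamma$ and $v<F(A)$ on $\partial D_t$. A family of compact sets $\Omega_t$, $0\le t<T$, is a \emph{weak solution} of the HMCF if, whenever $0\le a<b<T$,
\begin{align*}
D_a\subset\Int\Omega_a&\ \Longrightarrow\ D_b\subset\Int\Omega_b&&\text{for every inner barrier},\\
\Omega_a\subset\Int D_a&\ \Longrightarrow\ \Omega_b\subset\Int D_b&&\text{for every outer barrier}.
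\end{align*}
\end{defn}

By a \emph{classical solution} we mean a family of embedded hypersurfaces, $C^2$ in space and $C^1$ in time, with $A\in\Gamma$ and $v=F(A)$. Classical solutions are weak solutions. Our only geometric assumption is that $\Sigma_0$ is \emph{strictly star-shaped}:
\begin{equation}\tag{$\star$}
\la X,\nu\ra>0\qquad\text{on }\Sigma_0 .
\end{equation}

\medskip
\noindent{\bf Main Theorem.} {\em Let $n\geq2$ and let $\Sigma_0=\partial\Omega_0\subset\R^{n+1}$ be a closed, connected $C^{1,1}$ hypersurface satisfying $(\star)$. There is a weak solution $\Omega_t$, $0\le t<T<\infty$, starting from $\Omega_0$, and every weak solution starting from $\Omega_0$ agrees with it on their common interval. Moreover:
\begin{enumerate}
\item For $0<t<T$, $\Sigma_t=\partial\Omega_t$ is an embedded $C^{1,1}$ sphere. Its curvature and velocity are bounded on compact subintervals of $(0,T)$, and almost everywhere $A\in\overline\Gamma$ and $\sigma_n=v\,\sigma_{n-1}$.
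\item There is $T_*<T$ such that $\Sigma_t$ is a smooth, strictly convex classical solution on $[T_*,T)$. As $t\to T$ it shrinks to a point, and after rescaling it converges smoothly to a round sphere.
\item If $\Sigma_0$ is $C^2$ with $A\in\Gamma$, then the curvature and velocity are bounded up to $t=0$, $\Sigma_t\to\Sigma_0$ in the Hausdorff distance as $t\to0$, and
$$T=\frac1{(n-1)|S^n|}\int_{\Sigma_0}\sigma_{n-2}\,d\mu .$$
\item If $n=2$, then $|\Sigma_t|=4\pi(T-t)$ for $0<t<T$, and
$$4\pi T=\inf\{|\partial E|:\ E\supset\Omega_0\text{ a smooth compact domain}\}.$$
\end{enumerate}}
\medskip

If $\Sigma_0$ has points with $A\notin\overline\Gamma$, the solution jumps at $t=0$; for $n=2$, part (4) gives the area after the jump. The second result shows that weak solutions are needed even for smooth, mean convex data.

\begin{thm}\label{example}
For every $\beta>0$ there is a smooth, strictly star-shaped surface $\Sigma_0\subset\R^3$ with $H>0$ from which the HMCF has no classical solution on $[0,\beta T]$, where $T=|\Sigma_0|/4\pi$. Moreover, for all small $\ep>0$, the maximal smooth solution with $H>0$ of the flow with speed $K/H+\ep H$ starting from $\Sigma_0$ ends no later than $\beta T$, and $\inf H=0$ along it.
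\end{thm}

\noindent{\it Sketch of the proof.} We do not try to keep $A$ inside $\Gamma$. Instead we use \eqref{F} to approximate $F$ by concave, uniformly elliptic speeds $f$ defined on \emph{all} symmetric matrices. Along the approximating flows, the quantity $w=\la X,\nu\ra+2tf$ of Smoczyk \cite{Sm}, also used in \cite{DS}, stays positive. The two-point argument of Andrews, Langford and McCoy \cite{ALM} bounds the interior ball curvature by $Cw$; those authors already point out this use of $w$ for star-shaped data. Since $F\le\lambda_1$, all principal curvatures are then comparable wherever one of them is large. We show that a single point of large speed forces the whole hypersurface to be small and uniformly convex. Hence the approximations have uniformly bounded curvature until they are strictly convex. For uniqueness, we deform them into outer barriers by taking envelopes of small balls of variable radius.

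\smallskip
\emph{The paper is arranged as follows.} In section \ref{speed} we introduce the regularized speeds, and in section \ref{apriori} we derive estimates which do not depend on the regularization. Points of high curvature are analyzed in section \ref{high}. Existence and uniqueness are established in sections \ref{exist} and \ref{unique}, and the Main Theorem is proved in section \ref{main}. The last section contains the proof of Theorem \ref{example}.

\section{The speed and its regularization}\label{speed}

All matrices are symmetric, and $|M|^2=\tr M^2$. The function \eqref{F} is concave, nondecreasing and homogeneous of degree one. To write $v=F(A)$ in a nonsingular form, set
$$Q_{A,v}(M)=\tr(MAM)-v(\tr M)^2,\qquad G(A,v)=\min_{|M|=1}Q_{A,v}(M).$$
Then $G$ is Lipschitz, nondecreasing in $A$ and nonincreasing in $v$.

\begin{lem}\label{alg}
\begin{enumerate}
\item $A\in\Gamma$ if and only if $\tr(MAM)>0$ for all trace-free $M\neq0$. On $\Gamma$ we have $F=\sigma_n/\sigma_{n-1}$, and outside $\overline\Gamma$ we have $F=-\infty$.
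\item $G(A,v)>0$ if and only if $A\in\Gamma$ and $v<F(A)$.
\item If $G(A,v)=0$, then $A\in\overline\Gamma$ and $\sigma_n=v\sigma_{n-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $A$ diagonal and put $s_i=M_{ii}$. Then
$$Q_{A,v}(M)=\Big[\sum_i\lambda_is_i^2-v\Big(\sum_is_i\Big)^2\Big]+\sum_{i<j}(\lambda_i+\lambda_j)M_{ij}^2 .$$
The form in brackets has determinant $\sigma_n-v\sigma_{n-1}$, and its restriction to $\{\sum s_i=0\}$ has determinant $\sigma_{n-1}/n$. If this restriction is positive definite, then $\lambda_i+\lambda_j>0$ for all $i\ne j$.

Hence the condition in (1) defines an open convex cone containing $I$, on which $\sigma_{n-1}>0$ and on whose boundary $\sigma_{n-1}=0$. This cone is $\Gamma$. Outside $\overline\Gamma$, some trace-free $M$ has $\tr(MAM)<0$, so $F=-\infty$. For $A\in\Gamma$ the infimum in \eqref{F} is attained at a diagonal matrix, and (2) follows by homogeneity.

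If $G(A,v)=0$, then $A+sI\in\Gamma$ for $s>0$. The form in brackets is nonnegative, and it is not definite, for otherwise $G>0$. Its determinant therefore vanishes. This proves (3), and with $v=F(A)$ it completes (1).
\end{proof}

For $0<\ep\le1/2$ let
$$F_\ep(A)=\min\{\tr(MAM):\ \tr M=1,\ |M|\le1/\ep\}.$$
These functions are continuous and decrease to $F$ as $\ep\downarrow0$. Taking for $M$ a projection of rank one gives $F_\ep\le\lambda_1$. If $A>0$, the minimizer in \eqref{F} is $F(A)A^{-1}$, which has norm at most $1$; thus $F_\ep(A)=F(A)$. We define
$$f_\ep=\zeta_\ep*(F_\ep+\ep H)+\ep,\qquad H=\tr A,$$
where $\zeta_\ep$ is a radial mollifier on the space of symmetric matrices, supported in the ball of radius $\ep^3/4n$.

\begin{lem}\label{reg}
The function $f=f_\ep$ is smooth, concave and $O(n)$-invariant. Its derivative $(f^{ij})$ satisfies $\ep I\le(f^{ij})\le2\ep^{-2}I$. Furthermore:
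\begin{enumerate}
\item $|f-F_\ep-\ep H|\le2\ep$ and $F<f\le\lambda_1+\ep H+2\ep$.
\item $\ee:=f-f^{ij}A_{ij}$ satisfies $0\le\ee\le2\ep$.
\item If $\ep_j\to0$ and $\Lambda_j\geq1$, then $\Lambda_j^{-1}f_{\ep_j}(\Lambda_j\,\cdot)\to F$ in $C^\infty_{\rm loc}(\{A>0\})$.
\item If $|A|,|f(A)|\le L$, then $|G(A,f(A))|\le C(n,L)\,\ep$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $g=F_\ep+\ep H$ is the minimum of the linear functions $\tr(aA)$ with $a=M^2+\ep I$. This gives the first assertions. For $B$ in the support of $\zeta_\ep$ we have $|a||B|\le\ep/2$. So $\ep/2\le f-g\le3\ep/2$, and (1) follows because $H\ge0$ wherever $F>-\infty$. By Euler's identity for $g$,
$$\ee=\ep-\int Dg(A-B)\cdot B\ \zeta_\ep(B)\,dB,$$
which gives (2). Part (3) holds because $g=F+\ep H$ on $\{A>0\}$.

For (4), put $v=f(A)$, so that $|v-F_\ep(A)|\le C\ep$. The minimizer $M$ for $F_\ep(A)$ has $|M|^2\ge1/n$ and $Q_{A,v}(M)\le C\ep$. Hence $G\le C\ep$. Conversely, let $|M|=1$; we may assume $\tr M\geq0$. Then $M'=M+\ep I$ has $\tr M'\ge n\ep$ and $|M'|\le n$, so $M'/\tr M'$ competes in the definition of $F_\ep$. Thus $Q_{A,v}(M')\ge-C\ep$, and so $Q_{A,v}(M)\ge-C\ep$.
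\end{proof}

We will often use the following \emph{first contact principle}. Suppose that $D_t\subset\Int D_t'$ before some time, at which the boundaries touch. Then at the point of contact
\begin{equation}\label{contact}
A\ge A'\qquad\text{and}\qquad v\le v'.
\end{equation}
Since $F$ is nondecreasing, this shows in particular that classical solutions are weak solutions.

\section{A priori estimates}\label{apriori}

For a smooth embedding $X:S^n\to\R^{n+1}$ bounding $\Omega$, set
$$Z(x,y)=\frac{2\la X(x)-X(y),\nu(x)\ra}{|X(x)-X(y)|^2},\qquad \ok(x)=\sup_{y\ne x}Z(x,y),\qquad\uk(x)=\inf_{y\neq x}Z(x,y).$$
The functions $\ok$ and $\uk$ are continuous, and $\uk\le\lambda_1\le\lambda_n\le\ok$. If $\ok(x)>\lambda_n(x)$, the supremum is attained at some $y\neq x$, and likewise for $\uk$; see \cite{ALM}. The largest ball in $\Omega$ tangent at $X(x)$ has radius $1/\ok(x)$. A bound $\uk\ge-\kappa$ gives exterior tangent balls of radius $1/\kappa$.

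After a dilation we may assume that $\Omega_0$ lies in the open unit ball $B_1$. By $(\star)$, $\Sigma_0$ is a radial graph. Smoothing its radial function, we obtain smooth hypersurfaces $\Sigma_0^\ep\subset B_1$ which converge to $\Sigma_0$ in $C^1$, and in $C^2$ if $\Sigma_0$ is $C^2$. They satisfy
$$\la X,\nu\ra\ge\rho>0,\qquad |Z|\le k_0,$$
with $\rho$ and $k_0$ independent of $\ep$. For $\ep<1/k_0$ we solve the strictly parabolic equation
\begin{equation}\label{flow}
\partial_tX=-f\,\nu,\qquad f=f_\ep(A),
\end{equation}
starting from $\Sigma_0^\ep$. Let $[0,T_\ep)$ be the maximal interval on which the solution $\Sigma_t^\ep=\partial\Omega^\ep_t$ is smooth, is embedded, and satisfies $\ep\ok<1$. Since $f>F$, comparison with spheres gives $\Omega^\ep_t\subset B_1$ and $T_\ep\le n/2$. The estimates below hold on $[0,T_\ep)$, with constants depending only on $n,\rho,k_0$. Lemma \ref{reg}(1) gives
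\begin{equation}\label{low}
\lambda_1\ge f-n-2 .
\end{equation}

Write $A=(h_{ij})$, $|A|_f^2=f^{ij}h_{ik}h_{kj}\ge0$ and
$$\PP=\partial_t-f^{ij}\nabla_i\nabla_j-|A|_f^2 .$$
We have $\partial_t\nu=\nabla f$. The standard computations, with the Codazzi equations and Simons' identity, give
\begin{gather}
\PP f=0,\qquad \PP\la X-y,\nu\ra=-2f+\ee\quad(y\in\R^{n+1}),\label{ev1}\\
\PP h^i_j=f^{kl,pq}\nabla^ih_{kl}\nabla_jh_{pq}+\ee\,h^i_kh^k_j.\label{ev2}
\end{gather}

\begin{lem}\label{w}
Let $w_{y,s}=\la X-y,\nu\ra+2(t-s)f$. Then $\PP w_{y,s}\geq0$. If $w_{y,s}\ge c\ge0$ at time $s$, the same holds at all later times. In particular, $w:=w_{0,0}\geq\rho$ and $f\ge-1/(2t)$.
\end{lem}

\begin{proof}
By \eqref{ev1}, $\PP w_{y,s}=\ee\ge0$, so $\PP(w_{y,s}-c)\ge0$ and the maximum principle applies. The last bound uses $|X|\le1$.
\end{proof}

The next proof follows \cite{ALM}. We give the computation because $f$ is not homogeneous.

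\begin{lem}\label{inner}
There is a constant $C_0$ such that $\ok\le C_0w$.
\end{lem}

\begin{proof}
Let $\varphi=2k_0\rho^{-1}\exp(3t)\,w$. Then $\PP\varphi\ge3\varphi>0$, and $\varphi>\ok$ at $t=0$. Suppose that $\varphi=\ok$ for the first time at $(x,t)$. We claim that at this point
\begin{equation}\label{claim}
\PP\varphi\le\ee\,\varphi^2 .
\end{equation}
Since $\ee\varphi\le2\ep\ok<2$, this is a contradiction, and the lemma follows.

If $\varphi=\lambda_n$ at $(x,t)$, then \eqref{claim} follows from \eqref{ev2} and the concavity of $f$. Otherwise $\varphi>\lambda_n$, and $\varphi=Z(x,y)$ for some $y\ne x$. Write $X(y)-X(x)=d\,\omega$ with $d>0$ and $|\omega|=1$. The function
$$W(x,y,t)=\tfrac12\varphi(x,t)\,d^2+d\la\omega,\nu_x\ra$$
is nonnegative up to time $t$ and vanishes at $(x,y,t)$. The interior ball at $x$ touches the hypersurface at $y$. Therefore $\nu_y=\nu_x+\varphi d\,\omega$ is the reflection of $\nu_x$ in $\omega^\perp$.

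Choose normal coordinates at $x$ along principal directions $e_i$, and at $y$ along the reflected directions $e_i-2\la e_i,\omega\ra\omega$. The condition $\partial_{x_i}W=0$ reads
$$2(\varphi-\lambda_i)\la\omega,e_i\ra=d\,\nabla_i\varphi .$$
Using this and $\la\omega,\nu_x\ra=-\varphi d/2$, we find
\begin{align*}
\partial_{x_i}^2W&=\frac{d^2}2\big(\nabla_i\nabla_i\varphi-\varphi^2\lambda_i+\varphi\lambda_i^2\big)-\frac{d^2(\nabla_i\varphi)^2}{\varphi-\lambda_i}+d\la\omega,\nabla h_{ii}\ra+\varphi-\lambda_i,\\
\partial_{x_i}\partial_{y_i}W&=-(\varphi-\lambda_i),\qquad\qquad \partial^2_{y_i}W=\varphi-h_{ii}(y),\\
\partial_tW&=\frac{d^2}2\big(\partial_t\varphi-\varphi^2f_x\big)+f_x-f_y+d\la\omega,\nabla f\ra .
\end{align*}
The matrix $(f^{ij})$, evaluated at $x$, is diagonal. Hence
\begin{align*}
0&\ge\partial_tW-\sum_if^{ii}(\partial_{x_i}+\partial_{y_i})^2W\\
&\ge\frac{d^2}2\big(\PP\varphi-\ee\varphi^2\big)+\Big[f_x+\sum_if^{ii}\big(h_{ii}(y)-\lambda_i\big)-f_y\Big].
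\end{align*}
The last bracket is nonnegative by concavity. This proves \eqref{claim}.
\end{proof}

Since the speed is not odd, embeddedness is not automatic. The positivity of $w$ prevents two sheets from meeting on the outside.

\begin{lem}\label{outer}
There is a constant $C_1$ such that $\uk\ge-C_1/t$.
\end{lem}

\begin{proof}
By \eqref{low} and Lemma \ref{w}, we can choose $C_1>n/(2\rho)$ such that $t\lambda_1>-C_1$. Suppose that $t\uk=-C_1$ for the first time at $(x,t)$, and put $\kappa=C_1/t$. Then, in the notation above, $W=\frac12\kappa d^2-d\la\omega,\nu_x\ra$ attains a first zero at some $(x,y,t)$ with $y\ne x$.

The condition $\partial_{x_i}W=0$ gives $(\kappa+\lambda_i)\la\omega,e_i\ra=0$. Thus $\omega=\nu_x$ and $d=2/\kappa$. The segment from $X(x)$ to $X(y)$ is a diameter of an exterior ball, so $\nu_y=-\nu_x$. Now
$$0\ge\partial_tW=f_x+f_y-d/t .$$
Consequently
$$2\rho\le w_x+w_y=-d+2t(f_x+f_y)\le d=2t/C_1\le n/C_1,$$
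contrary to the choice of $C_1$.
\end{proof}

\begin{lem}\label{time}
There are $t_0,\Lambda_0>0$ such that $f\le\Lambda_0$ for $t\le t_0$. For each $\Lambda>\Lambda_0$ and all $\ep<\ep(\Lambda)$, there is a first time $t(\ep,\Lambda)\in(t_0,T_\ep)$ at which $\max f=\Lambda$.
\end{lem}

\begin{proof}
By \eqref{low} and Lemma \ref{inner}, $f\le C_0(1+2tf)+n+2$. This gives the first assertion with $t_0=1/(4C_0)$.

Suppose that $f<\Lambda$ on $[0,T_\ep)$. Then $\ok\le C_0(1+n\Lambda)\le1/(2\ep)$ for small $\ep$. By Lemma \ref{outer}, the hypersurfaces have uniform interior and exterior balls as $t\to T_\ep$. The Evans--Krylov and Schauder estimates \cite{L} then continue the solution past $T_\ep$, smooth, embedded and with $\ep\ok<1$. This contradicts maximality.
\end{proof}

\section{Points of high curvature}\label{high}

We now show that the speed cannot become large before the hypersurface is convex.

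\begin{prop}\label{convex}
There are $\Lambda>\Lambda_0$, $\theta\in(0,t_0)$ and a sequence $\ep_j\to0$ such that, with $t_j=t(\ep_j,\Lambda)$,
$$\lambda_1\ge\theta\quad\text{on }\Sigma_t^{\ep_j}\quad\text{for }t_j-\theta\le t\le t_j .$$
\end{prop}

We will use two estimates of Krylov and Safonov \cite[Chapter VII]{L}. Let $\mathcal L=\partial_s-a^{ij}\partial_i\partial_j-b^i\partial_i$ be uniformly parabolic, with bounded measurable coefficients, on $Q_r=B_r\times(-r^2,0]$. Let $u\geq0$ be of class $C^2$.
\begin{itemize}
\item \emph{Local maximum principle.} If $\mathcal Lu\le0$, then $u(0,0)\le C\int_{Q_r}u$.
\item \emph{Harnack inequality.} If $|\mathcal Lu|\le\eta$, then
$$\sup_{B_{r/2}\times(-3r^2/4,-r^2/2)}u\le C\Big(\inf_{B_{r/2}\times(-r^2/4,0]}u+\eta\Big).$$
\end{itemize}
Here $C$ depends only on $n$, $r$ and the bounds on the coefficients.

\begin{proof}[Proof of Proposition \ref{convex}]
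Suppose that the proposition fails. Then for each large integer $j$ there is $\ep_j<\min\{1/j,\ep(j)\}$ for which the asserted inequality fails with $\Lambda=j$ and $\theta=j^{-2}$. Put $t_j=t(\ep_j,j)$. Translate a point where $f=j$ at time $t_j$ to the origin, dilate space by $j$, and set $s=j^2(t-t_j)$.

We keep the same letters for the rescaled quantities and omit the index $j$. Constants will not depend on $j$. We will prove that, along a subsequence,
\begin{equation}\label{goal}
\lambda_1\ge c>0\qquad\text{for }-1\le s\le0 .
\end{equation}
In the original scale this says $\lambda_1\ge cj$ on $[t_j-j^{-2},t_j]$, which is a contradiction.

Since $t_j>t_0$, the estimates of section \ref{apriori} give $\eta=\eta_j\to0$ such that, for $-4\le s\le0$,
\begin{equation}\label{resc}
-\eta\le f\le1,\qquad f-\eta\le\lambda_1\le\ok\le C_2(f+2\eta),\qquad\uk\ge-\eta .
\end{equation}
Also $f=1$ at the origin when $s=0$. The hypersurfaces therefore have bounded speed and uniform interior and exterior balls. On parabolic cylinders of a fixed size they are graphs with bounded gradient, Hessian and time derivative. In these coordinates, any operator $\partial_s-a^{ij}\nabla_i\nabla_j$ with $(a^{ij})$ uniformly elliptic has the form $\mathcal L$ above. From \eqref{resc} we also get
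\begin{equation}\label{pinch}
0<f+2\eta\le\lambda_i+3\eta\le(C_2+3)(f+2\eta)\qquad(1\le i\le n).
\end{equation}

\smallskip
\noindent\emph{Step 1. There are $c_1>0$ and $s_j\in[-1,0]$ such that $\int_{\Sigma_{s_j}\cap B_1}|A|^n\,d\mu\ge c_1$.}

Where $f\ge1/2$, the shape operator lies in a fixed compact subset of $\{A>0\}$. By Lemma \ref{reg}(3), $(f^{ij})$ is uniformly elliptic there and $|A|_f^2\le C_3$. Fix a small $r$ with $\exp(-C_3r^2)\ge3/4$. On the graph cylinder $Q_r$ at the origin, put
$$\psi=\Big(\exp\big(-C_3(s+r^2)\big)f-\tfrac12\Big)_+^3 .$$
Let $a^{ij}=f^{ij}$ where $\psi>0$, and $a^{ij}=g^{ij}$ elsewhere. Since $\PP f=0$, the function $\psi$ is a $C^2$ subsolution of $\partial_s-a^{ij}\nabla_i\nabla_j$. Also $\psi\le1$ and $\psi(0,0)\ge4^{-3}$. By the local maximum principle, the set $\{f>1/2\}$ has measure at least $c>0$ in $Q_r$. On this set $\lambda_1\ge1/4$, and the claim follows from Fubini's theorem.

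\smallskip
\noindent\emph{Step 2. The diameter of $\Sigma_s$ is bounded for $-4\le s\le0$.}

The argument is an integral version of Hamilton's theorem that complete, pinched, strictly convex hypersurfaces are compact \cite{Ha}. Since the speed is bounded, it suffices to treat $\Sigma=\Sigma_{s_j}$. Suppose that its diameter tends to infinity along a subsequence, and fix $R>2$.

As $\Sigma$ is connected, for large $j$ it contains a point $Y$ with $|Y|=4R$. For $X\in\Sigma\cap\overline B_R$, the bound $\uk\ge-\eta$ gives $\la Y,\nu\ra\le R+13\eta R^2\le2R$. So the Gauss map takes $\Sigma\cap\overline B_R$ into the cap $\{\la\nu,Y/|Y|\ra\le1/2\}$. On this cap the volume form of $S^n$ equals $d\alpha$, for an $(n-1)$-form $\alpha$ with $|\alpha|\le C(n)$. Hence, on $\Sigma\cap\overline B_R$,
\begin{equation}\label{exact}
\sigma_n\,d\mu=d(\nu^*\alpha),\qquad|\nu^*\alpha|\le C|A|^{n-1}.
\end{equation}

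Let $r\le R$ and let $j$ be large. The map $(X,\tau)\mapsto X+\tau\nu$ from $(\Sigma\cap B_r)\times(0,r)$ to $B_{2r}$ is injective with Jacobian at least $1/2$, again because $\uk\geq-\eta$. Therefore $|\Sigma\cap B_r|\le Cr^n$. Let $\phi=1$ on $B_1$, $\phi=\log(R/|X|)/\log R$ on $B_R\setminus B_1$, and $\phi=0$ elsewhere. The area bound gives
$$\int_\Sigma|\nabla\phi|^n\le C(\log R)^{1-n}.$$

By \eqref{pinch}, $|A|^n\le C\sigma_n+C\eta$. Stokes' theorem and \eqref{exact} now yield
$$\int_\Sigma\phi^n|A|^n\le C\int_\Sigma\phi^{n-1}|A|^{n-1}|\nabla\phi|+C\eta R^n .$$
By Young's inequality and Step 1,
$$c_1\le C(\log R)^{1-n}+C\eta R^n .$$
Letting $j\to\infty$ and then $R\to\infty$, we reach a contradiction, since $n\ge2$.

\smallskip
\noindent\emph{Step 3. The speed is bounded below for $-1\le s\le0$.}

Set $a=(f+2\eta)/(H+3n\eta)$. By \eqref{pinch}, $a$ lies between two positive constants, and $f=aH+O(\eta)$. Since $\Delta X=-H\nu$, it follows that
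$$\partial_sX=a\,\Delta X+O(\eta).$$
Fix $p\in S^n$ and consider the height function
$$\ell(q,s)=\la X(p,-3)-X(q,s),\,\nu(p,-3)\ra .$$
It satisfies $|(\partial_s-a\Delta)\ell|\le C\eta$. At $s=-3$ we have $\ell\ge-C\eta$, by Step 2 and $\uk\ge-\eta$. The maximum principle gives $\ell\ge-C\eta$ on $[-3,0]$.

The region bounded by $\Sigma_{-2}$ contains a ball of radius $1/(3C_2)$. So $\max\ell(\cdot,-2)\ge1/(3C_2)$ for large $j$. By Step 2, each of the connected hypersurfaces $\Sigma_s$ is covered by a bounded number of graph neighborhoods. Applying the Harnack inequality to $\ell+C\eta$ a bounded number of times, we obtain, for large $j$,
$$\ell(q,s)\ge c_2>0\qquad\text{for all }q\in S^n,\ s\in[-1,0],$$
with $c_2$ independent of $p$.

We convert this displacement into a speed bound, as in \cite{CDS,AMZ}. Fix $q$ and $s\in[-1,0]$, and let $y=X(q,s)$. Since $p$ was arbitrary, $w_{y,-3}\ge c_2$ on all of $\Sigma_{-3}$. Lemma \ref{w} is scale invariant, so $w_{y,-3}\geq c_2$ on $\Sigma_s$ as well. At the point $q$ this reads $2(s+3)f(q,s)\ge c_2$. Thus $\lambda_1\ge c_2/6-\eta$, which proves \eqref{goal}.
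\end{proof}

\section{Existence of a weak solution}\label{exist}

From now on $\Lambda,\theta,\ep_j,t_j$ are as in Proposition \ref{convex}. We write $\Omega_t^j=\Omega_t^{\ep_j}$ and $\Sigma_t^j=\partial\Omega^j_t$. Passing to a subsequence, we may assume that $t_j\to T_1\ge t_0$.

\begin{prop}\label{existence}
There is a weak solution starting from $\Omega_0$ which has properties {\rm(1)} and {\rm(2)} of the Main Theorem, with $T_*<T_1\le T$. Along a subsequence, $\Sigma_t^j\to\Sigma_t$ in $C^1$, locally uniformly on $(0,T_1)$, and the convergence is smooth at $t=T_*$.
\end{prop}

\begin{proof}
On $[0,t_j]$ we have $f\le\Lambda$. By Lemmas \ref{w}--\ref{outer}, for each $\tau>0$,
\begin{equation}\label{bounds}
|f|+\ok+|\uk|\le C(\tau)\qquad\text{on }[\tau,t_j].
\end{equation}
The Arzel\`a--Ascoli theorem gives a subsequential $C^1$ limit $\Sigma_t=\partial\Omega_t$ for $0<t<T_1$. It has interior and exterior tangent balls of locally uniform radius, so it is an embedded $C^{1,1}$ sphere. Locally it is the graph of a function $u$ with $D^2u$ and $u_t$ bounded.

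By Lemma \ref{reg}(4), $G(A,f)\to0$ locally uniformly along the approximations. Since $G$ is continuous and monotone, $u$ is a viscosity solution of $G(A,v)=0$. A function with bounded $D^2u$ and $u_t$ has a second order parabolic Taylor expansion almost everywhere. So $G(A,v)=0$ almost everywhere, and Lemma \ref{alg}(3) gives property (1) on $(0,T_1)$.

On $[t_j-\theta,t_j]$ the shape operators lie in a fixed compact subset of $\{A>0\}$. By Lemma \ref{reg}(3) and the Evans--Krylov and Schauder estimates, the convergence is smooth on $(T_1-\theta,T_1)$. There the limit is a strictly convex classical solution. Fix $T_*\in(T_1-\theta,T_1)$. By Andrews' theorem \cite{A}, the solution continues, smooth and strictly convex, until it shrinks to a round point at a time $T$. This defines $\Omega_t$ on $[0,T)$ and gives (1) and (2).

It remains to check the barrier conditions. As the solution is classical after $T_*$, we need only consider $[a,b]\subset[0,T_*]$. Let $D_t$ be an inner barrier with $D_a\subset\Int\Omega_a$. The continuous functions $F_\ep$ decrease to $F$. By compactness and Lemma \ref{reg}(1), $v>f_{\ep_j}(A)$ on $\partial D_t$ for large $j$. Also $D_a\subset\Int\Omega_a^j$ for large $j$. By \eqref{contact}, $D_b\subset\Omega_b^j$, and so $D_b\subset\Omega_b$. The same holds for all small translates of the barrier, whence $D_b\subset\Int\Omega_b$. Outer barriers are handled in the same way, using $v<F(A)<f_{\ep_j}(A)$.
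\end{proof}

\section{Comparison with barriers and uniqueness}\label{unique}

The regularized flows are inner barriers, because $f>F$. The difficulty lies on the other side: they need not satisfy $A\in\Gamma$, and $f-F$ need not be small. The following lemma turns them into outer barriers. It requires no bound on $\nabla A$ or $\nabla v$.

\begin{lem}\label{envelope}
For each $L$ there is $\delta_0=\delta_0(n,L)>0$ with the following property. Let $\Sigma_t=\partial\Omega_t\subset B_1$, $a\le t\le b$, be a smooth family of embedded spheres with $|v|+\ok+|\uk|\le L$. If $0<\delta<\delta_0$ and $G(A,v)\ge-\delta$, then there is an outer barrier $D_t$ which agrees with $\Omega_t$ outside the $\delta$-neighborhood of $\Sigma_t$.
\end{lem}

\begin{proof}
Parametrize the family so that $\partial_tX=-v\nu$, and set
$$r=\delta|X|^2,\qquad N=\nabla r+\sqrt{1-|\nabla r|^2}\;\nu,\qquad Y=X-rN .$$
Thus $Y$ is the inner envelope of the balls of radius $r$ centered on $\Sigma_t$. With $m=1-2\delta\la X,\nu\ra$ we have
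$$\nabla^2r=2\delta I+(m-1)A,\qquad\partial_tr=(m-1)v .$$
In particular $|\nabla N|\le C$ and $|\nabla(Y-X)|\le C\delta$, while $|Y-X|<\delta$. Here and below, constants depend only on $n$ and $L$. The bounds on $\ok$ and $\uk$ make intrinsic and extrinsic distances on $\Sigma_t$ comparable below a fixed scale. So for small $\delta$, $Y$ is an embedding. It bounds a domain $D_t$ which agrees with $\Omega_t$ outside the $\delta$-neighborhood of $\Sigma_t$.

Since $|N|=1$ and $\la\partial_iY,N\ra=\la\partial_iX,N\ra-\partial_ir=0$, the outer unit normal of $D_t$ is $N$. In an orthonormal frame of $\Sigma_t$, the two fundamental forms of $Y$ are
\begin{align*}
\la\partial_iY,\partial_jY\ra&=(I-2rA)_{ij}+O(\delta^2),\\
\la\partial_iN,\partial_jY\ra&=\la\partial_iN,\partial_jX\ra-r\la\partial_iN,\partial_jN\ra=(A+\nabla^2r-rA^2)_{ij}+O(\delta^2).
\end{align*}
Hence the shape operator of $Y$ is conjugate to a symmetric matrix
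$$\tilde A=mA+2\delta I+rA^2+O(\delta^2).$$
The inward velocity of $Y$ is
$$\tilde v=-\la\partial_tY,N\ra=v\sqrt{1-|\nabla r|^2}+\partial_tr=mv+O(\delta^2).$$
Since $rA^2\ge0$, we conclude that
$$G(\tilde A,\tilde v)\ge m\,G(A,v)+2\delta-C\delta^2\ge\delta-C'\delta^2>0 .$$
By Lemma \ref{alg}(2), $D_t$ is an outer barrier.
\end{proof}

\begin{prop}\label{uniqueness}
Every weak solution $\Omega_t'$ with $\Omega_0'=\Omega_0$ agrees with the solution $\Omega_t$ of Proposition \ref{existence} on their common interval.
\end{prop}

\begin{proof}
Both kinds of barrier are preserved by the scaling $D_t\mapsto\mu D_{t/\mu^2}$. First let $0<t<T_1$.

Take $\mu<1$ close to $1$. By $(\star)$, $\mu\Omega_0^j\subset\Int\Omega_0$ for large $j$. Since $\Omega^j$ is an inner barrier, $\mu\Omega^j_{t/\mu^2}\subset\Omega_t'$. Letting $j\to\infty$ and $\mu\to1$ gives $\Omega_t\subset\Omega_t'$.

Now take $\mu>1$. The set $\mu^{-1}\Omega_0$ has positive distance from $\Sigma_0$, and the inward speed of $\Sigma^j$ is at most $\Lambda$. So there is $\gamma=\gamma(\mu)>0$ such that, for all small $\tau>0$ and large $j$,
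\begin{equation}\label{margin}
\mu^{-1}\Omega_0\subset\Omega^j_\tau,\qquad\operatorname{dist}(\mu^{-1}\Omega_0,\Sigma^j_\tau)\ge\gamma .
\end{equation}
Fix such a $\tau$ with $\tau+t/\mu^2<T_1$, and then a small $\delta<\gamma$. By \eqref{bounds} and Lemma \ref{reg}(4), Lemma \ref{envelope} applies to $\Omega^j$ on $[\tau,\tau+t/\mu^2]$ when $j$ is large. The resulting outer barrier satisfies $\Omega_0\subset\Int\mu D_\tau$. Hence $\Omega'_t\subset\mu D_{\tau+t/\mu^2}$. Letting $j\to\infty$, $\delta\to0$, $\tau\to0$ and $\mu\to1$, in this order, gives $\Omega_t'\subset\Omega_t$.

For the remaining times, move the origin to the final point of $\Omega_t$. Since $F>0$ after time $T_*$, the family
$$\mu\,\Omega_{T_*+\mu^{-3}(t-T_*)}$$
is an inner barrier if $\mu<1$ and an outer barrier if $\mu>1$. Compare these with $\Omega'_t$ from time $T_*$ on, and let $\mu\to1$.
\end{proof}

\section{The proof of the Main Theorem}\label{main}

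Existence, uniqueness and parts (1) and (2) are contained in Propositions \ref{existence} and \ref{uniqueness}. For the lifespan we use the variational formula \cite{R}
$$\frac d{dt}\int\sigma_{n-2}\,d\mu=-(n-1)\int v\,\sigma_{n-1}\,d\mu,$$
together with $\int\sigma_n\,d\mu=|S^n|$. Consider a time interval on which $|A|$, $|f|$ and the areas of the $\Sigma^j_t$ are bounded independently of $j$. By Lemmas \ref{reg}(4) and \ref{alg}(3) and compactness, $f\sigma_{n-1}-\sigma_n\to0$ uniformly there. Hence
\begin{equation}\label{rate}
\frac d{dt}\int_{\Sigma_t^j}\sigma_{n-2}\,d\mu\longrightarrow-(n-1)|S^n|\qquad\text{uniformly}.
\end{equation}
The classical solution on $[T_*,T)$ has exactly this rate and ends in a round point. So
\begin{equation}\label{end}
\int_{\Sigma_t}\sigma_{n-2}\,d\mu=(n-1)|S^n|(T-t)\qquad\text{for }T_*\le t<T.
\end{equation}

\begin{proof}[Proof of part (3)]
Here $\Sigma_0^j\to\Sigma_0$ in $C^2$. So at $t=0$ we have $f>F\ge-\beta\rho$, for some $\beta>0$ independent of $j$. Since $\PP(f+\beta w)\ge0$, the inequality $f+\beta w\ge0$ is preserved. It implies $(1+2\beta t)f\ge-\beta$, and so $f\geq-\beta$.

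By \eqref{low} and Lemma \ref{inner}, $|f|$ and $|A|$ are now uniformly bounded on $[0,t_j]$. So are the areas, because $\partial_t\,d\mu=-fH\,d\mu$. This proves the assertions about $t=0$. The formula for $T$ follows by integrating \eqref{rate} over $[0,T_*]$ and using \eqref{end}.
\end{proof}

\begin{proof}[Proof of part (4)]
Let $n=2$. Areas converge under $C^1$ convergence, so \eqref{rate} and \eqref{end} give $|\Sigma_t|=4\pi(T-t)$ for $0<t<T$. Let $P$ be the infimum in (4). By \eqref{margin}, $P\le\mu^2|\Sigma_\tau|\le4\pi\mu^2T$ for every $\mu>1$. Thus $P\le4\pi T$.

For the converse, we first show that if $0<t<T_*$ and $E$ is a smooth compact domain with $\Omega_t\subset\Int E$, then
\begin{equation}\label{min}
|\Sigma_t|\le|\partial E| .
\end{equation}
The surfaces $\sqrt{t/s}\,\Sigma_s^j$, $\tau\le s\le t$, move inward with speed $\frac12t^{1/2}s^{-3/2}w>0$. They therefore foliate an annular region. For small $\tau$ and large $j$ this region contains $E\setminus\Omega_t^j$, since $\Omega_\tau^j\supset B_{\rho/2}$. Testing Lemma \ref{reg}(4) with a trace-free $M$ shows that the leaves have $H\ge-C(\tau)\ep_j$. Apply the divergence theorem on $E\setminus\Omega_t^j$ to the unit normal field of the foliation. This gives $|\Sigma_t^j|\le|\partial E|+o(1)$, and \eqref{min} follows.

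Now let $E\supset\Omega_0$ be any smooth compact domain, and let $\mu>1$. We use two facts from \cite[Section 1 and Lemma 5.6]{HI}. The strictly minimizing hull of a smooth compact domain in $\R^3$ has a $C^{1,1}$ boundary of no larger area. Moreover, this hull can be approximated in $C^1$ by smooth domains with $H>0$. Applied to $\mu E$, these facts give a smooth domain $D$ with
$$H>0\ \text{ on }\partial D,\qquad\Omega_0\subset\Int D,\qquad|\partial D|\le\mu^3|\partial E| .$$
Move $\partial D$ with the constant inward velocity $\min_{\partial D}F-1$. For a short time this is an outer barrier $D_t$, so $\Omega_t\subset\Int D_t$. By \eqref{min}, $4\pi(T-t)\le|\partial D_t|$. Letting $t\to0$ and $\mu\to1$ gives $4\pi T\le|\partial E|$.
\end{proof}

\section{Vanishing of the mean curvature}\label{counter}

In this final section we prove Theorem \ref{example}. The surface will have a very flat convex tip in the middle of a monkey saddle. By symmetry the tip is umbilic, so it must move inward as long as $H>0$. The surrounding saddle, however, pulls it outward.

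\begin{proof}[Proof of Theorem \ref{example}]
\emph{The initial surface.} Use coordinates $(x,z)\in\R^2\times\R$. Fix a smooth convex body of revolution in $\{z\le0\}$ which contains the cylinder $\{|x|\le2,\ -2\le z\le0\}$ and has positive curvature off the top disc of this cylinder. We may assume that its upper boundary over $|x|\le5$ is a graph $z=-\psi(x)$. Then $\psi$ is radial and convex, and it vanishes for $|x|\le2$.

Let $\chi$ be a radial cutoff with $\chi=1$ for $|x|\le3$ and $\chi=0$ for $|x|\ge4$. For small $\delta>0$, set
$$\tau=\delta^{5/2},\qquad t_1=\delta^{9/4},\qquad p(x)=x_1^3-3x_1x_2^2 .$$
Let $\Sigma_0=\partial\Omega_0$ be the surface obtained by replacing $-\psi$ with
$$u=-\psi+\chi\,(\delta p-\tau|x|^2).$$
It is invariant under rotation by $2\pi/3$ about the $z$-axis. It is strictly star-shaped about $(0,0,-1)$ and has interior tangent balls of some radius $r_1$, uniformly in $\delta$.

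Over $|x|\le3$, since $\Delta p=0$ and $\Delta\psi\ge|D\psi|/3$,
$$\sqrt{1+|Du|^2}\,H=-\Delta u+\frac{u_iu_ju_{ij}}{1+|Du|^2}\ge c\,\Delta\psi+4\tau-C\delta\big(|D\psi|^2+\delta^2\big)>0$$
for small $\delta$. On the rest of the surface, $H>0$ by continuity in $\delta$. Finally $|\Sigma_0|$ is bounded below, so $t_1<\min\{\beta,1\}\,T$ for small $\delta$.

We claim that for $0\le\ep\le1/8$ there is no embedded solution $\Sigma_t=\partial\Omega_t$ of $v=F+\ep H$ on $[0,t_1]$ which is $C^2$ in space and $C^1$ in time, has $H>0$, and is invariant under the rotation. Suppose that there is one.

\smallskip
\emph{The tip moves inward.} At a point of $\Sigma_t$ on the $z$-axis, symmetry forces the tangent plane to be horizontal and the point to be umbilic. So $v=(\frac14+\ep)H>0$ there. The highest point of $\Omega_t$ on the axis therefore descends, and
\begin{equation}\label{axis}
(0,0,z)\notin\Omega_{t_1}\qquad\text{for }z>0 .
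\end{equation}

\smallskip
\emph{The tip moves outward.} Choose a smooth function $\phi\le2$ on $\{|x|\le1\}$, independent of $\delta$, with $\phi=1+|x|^2$ for $|x|\le1/2$ and $\phi=-4/r_1$ on $|x|=1$. Put
$$b(x,t)=\delta p(x)+(t+\tau)\phi(x)-4\tau,\qquad E_t=\{|x|\le1,\ -1\le z\le b(x,t)\}.$$
Since $b(\cdot,0)\le u-\tau$, we have $E_0\subset\Int\Omega_0$. We will show that $E_t\subset\Int\Omega_t$ up to time $t_1$.

A point of $\Omega_0$ at distance $d$ from $\Sigma_0$ lies at depth $d$ in a ball of radius at least $r_1$ contained in $\Omega_0$. Shrinking this ball with speed $2/r_1$ and using \eqref{contact}, we see that the point lies in $\Int\Omega_t$ if $d>2t/r_1$ and $t\le t_1$. On $|x|=1$ we have $u-b>4t/r_1$, and the slope of $u$ is small for $|x|\le2$. Hence the side and the bottom of $E_t$ stay in $\Int\Omega_t$.

A first contact with $\Sigma_t$ can thus occur only on the graph of $b$ over $|x|<1$. Denote the quantities of this graph by a subscript $b$. By \eqref{contact}, at such a point
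\begin{equation}\label{touch}
H_b>0,\qquad -2\le v_b\le F(A_b)+\ep H_b .
\end{equation}
We have $|Db|+|D^2b|=O(\delta)$. For $|x|\le1/2$ this gives
$$\sqrt{1+|Db|^2}\,H_b=-4(t+\tau)+O(\delta^3)<0 ,$$
contrary to \eqref{touch}. For $1/2\le|x|\le1$ we use $\det D^2p=-36|x|^2$ to get $K_b\le-7\delta^2$, while $0<H_b\le C\delta^{9/4}$. So $F(A_b)=K_b/H_b\le-c\,\delta^{-1/4}$, which again contradicts \eqref{touch} for small $\delta$.

Therefore $E_{t_1}\subset\Omega_{t_1}$. But $b(0,t_1)=t_1-3\tau>0$, contradicting \eqref{axis}. This proves the claim.

\smallskip
\emph{Conclusion.} A classical solution of the HMCF on $[0,t_1]$ would be the unique weak solution, and hence invariant under the rotation. By the claim with $\ep=0$, there is none.

For $\ep>0$, the speed $F+\ep H$ is smooth, strictly elliptic and concave on the convex cone $\{H>0\}$. It has $\ee=0$ and is at most $\lambda_1+\ep H$. After a translation and a dilation, Lemmas \ref{w}--\ref{outer} and the first assertion of Lemma \ref{time} therefore hold for it, with the same proofs and with constants independent of $\delta$ and $\ep$. So for small $\delta$ and $\ep$, the solution stays embedded with bounded curvature as long as it is smooth with $H>0$ and $t\le t_1$. It is invariant under the rotation, by uniqueness for strictly parabolic equations.

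By the claim, its maximal time is at most $t_1$. If $H$ were bounded away from zero up to that time, the Evans--Krylov and Schauder estimates would extend the solution further. Hence $\inf H=0$.
\end{proof}

\end{document}
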